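\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Cb{{\mathbb C}}
\def\Ab{{\mathbb A}}
\def\Pb{{\mathbb P}}
\def\Gm{{\mathbb G}_m}
\def\Oc{{\mathcal O}}
\def\Kc{{\mathcal K}}
\def\Gc{{\mathcal G}}
\def\Fu{\mathfrak{u}}
\def\Fk{\mathfrak{k}}
\def\Fh{\mathfrak{h}}
\def\Fq{\mathfrak{q}}
\def\FF{\mathfrak{F}}
\def\GL{\mathrm{GL}}
\def\Sp{\mathrm{Sp}}
\def\RW{\mathrm{RW}}
\def\Spec{\mathop{\rm Spec}}
\def\ot{\otimes}

\begin{document}

\title{Jet groups and universal classes\\ in coherent cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the natural cohomology classes of smooth morphisms, with
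coefficients in tensor bundles, are exactly the Gelfand--Fuks classes of the
group of formal coordinate changes. These classes are linearly independent
already along projective subvarieties of the least possible dimension. By the
same method, every nonzero class in Kontsevich's graph cohomology, whatever the
valence of its vertices, has a nonzero Rozansky--Witten class on some smooth
quasi-projective symplectic variety.
\end{abstract}

\section*{Introduction}

The cohomology of formal vector fields produces characteristic classes in many
settings, and in each of them one has to decide which of these classes actually
occur. For foliations this is the realization problem that goes back to Bott and
Haefliger~\cite{BH}. In complex geometry, the formal geometry of Gelfand and
Kazhdan~\cite{GK} attaches to every cohomology class of the Lie algebra $L_1(n)$
of vector fields vanishing to second order a class in the coherent cohomology of
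a tensor bundle. Kapranov~\cite{Ka} and Kontsevich~\cite{Ko2} showed that the
Hamiltonian version of this construction gives the invariants of Rozansky and
Witten~\cite{RW}, and extends them from trivalent graphs to all of graph
cohomology.
\smallskip

Most of the classes known to be nonzero are products and contractions of the
Atiyah class~\cite{At}. Such are the Chern classes, the big Chern classes
studied on Grassmannians by Ramadoss~\cite{Ra}, and the trivalent invariants of
hyperk\"ahler manifolds~\cite{RW,HS}. They do not exhaust the Lie algebra
cohomology. For $n=1$ they account for just one of the infinitely many classes
found by Goncharova~\cite{Go}. Graph cohomology also contains non-trivalent
classes (see~\cite{KWZ}), and we know of no complex symplectic manifold in the
literature on which one of these is nonzero.
\smallskip

In this paper we solve the realization problem in coherent cohomology. In every
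relative dimension and every degree, the Gelfand--Fuks classes of smooth
morphisms are linearly independent, and there are no other natural classes. In
the symplectic case, all the higher Rozansky--Witten classes occur. The
difficulty is that the universal example is a bundle of formal discs, which need
not come from any variety. We overcome it by means of a ramified cover that
preserves the classes of a given weight and kills the obstructions in all higher
weights.
\smallskip

The plan is as follows. In \S\ref{S1} we recall the cohomology of jet groups and
the characteristic map. In \S\ref{S2} we start from an approximation of the
classifying space in the manner of Totaro~\cite{To}, and turn it into a bundle
of formal discs over a projective variety with ample conormal bundle. Projective
approximations of other classifying spaces are used in~\cite{ABM}.
\smallskip

That negative neighbourhoods are algebraizable is a principle due to
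Grauert~\cite{Gr} and Artin~\cite{Ar1,Ar2}. In \S\ref{S3} we prove the version
that we need and deduce the linear independence (Theorem~\ref{indep}). In
\S\ref{S4} we show that every natural class is a Gelfand--Fuks class
(Theorem~\ref{classif}). The scaling argument there is modelled on the one
behind Gilkey's theorem for natural differential forms (see~\cite{ABP}).
\smallskip

The symplectic case (Theorem~\ref{graphs}) is treated in \S\ref{S5}, with the
help of a contact form of Sternberg's minimal coupling~\cite{St}. In \S\ref{S6}
we list the natural classes of families of curves and write down the first
cocycles.
\smallskip

Our results do not settle the Bott--Haefliger problem for real foliations. The
symplectic varieties that we construct are not compact, and the projective
morphisms of Theorem~\ref{indep} may have singularities away from the section on
which the classes are detected. Whether these two restrictions can be removed
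is left open.

\tableofcontents

\section{The jet group and its characteristic map}\label{S1}

We work over $\Cb$. Unless the context indicates otherwise, schemes are
separated and of finite type. The cohomology of an algebraic group is computed
with regular cochains.

Let $V=\Cb^n$. Let $G_k$ be the group of $(k+1)$-jets of automorphisms of
$(V,0)$, and put $G=\varprojlim G_k$. Then $G_k=\GL_n\ltimes U_k$ with $U_k$
unipotent. The Lie algebra of $U=\varprojlim U_k$ is
\[
\Fu=L_1(n)=\prod_{j\ge1}\Fu_j,\qquad \Fu_j=S^{j+1}V^*\ot V .
\]
A graded subalgebra $\Fk=\prod\Fk_j$ of $\Fu$ defines subgroups $K_k\subset U_k$
and $K\subset U$. Its continuous cochain complex is graded by {\em weight}, with
$\Fk_j^*$ in weight $j$. The part of weight $w$ is finite dimensional, lies in
degrees at most $w$, and involves only $\Fk/\Fk_{>w}$. We write $H^q(\Fk)_w$ for
its cohomology.

\begin{lemma}\label{vanest}
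Let $Q=R\ltimes Q^+$, where $R$ is reductive and $Q^+$ is unipotent with Lie
algebra $\Fq$. Let $M$ be an $R$-module.
\begin{itemize}
\item[\rm(a)] $H^*(Q,M)$ is naturally the cohomology of $(\wedge\Fq^*\ot M)^R$.
\item[\rm(b)] Suppose that a central one-parameter subgroup of $R$ acts
trivially on $M$ and grades $\Fq$ in non-negative degrees. Let $Q_0^+$ be the
subgroup of degree zero, and $\rho:Q\to R\ltimes Q_0^+$ the retraction. Then
every class in $H^*(Q,M)$ is the pull-back by $\rho$ of its restriction to
$R\ltimes Q_0^+$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is due to Hochschild~\cite{Ho}: a reductive group has no higher
cohomology, and a unipotent group has the cohomology of its Lie algebra. (For
the Hopf algebra of regular functions on $G$, the reduction to invariants is
carried out in~\cite[Proposition 3.1]{MR}.) In (b), an invariant cochain has
total degree zero, so it vanishes as soon as one argument has positive degree.
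\end{proof}

A {\em tensor module of weight $w$} is a finite dimensional rational
$\GL_n$-module $M$ on which a scalar $\lambda$ acts by $\lambda^{-w}$. For
example, $V^{\ot a}\ot V^{*\ot b}$ has weight $b-a$. By Lemma~\ref{vanest},
\begin{equation}\label{HG}
H^q(G,M):=H^q(G_k,M)=\bigl(H^q(\Fu)_w\ot M\bigr)^{\GL_n}\qquad(k\ge w).
\end{equation}

A torsor $P$ over a scheme $Y$ under a linear algebraic group $\Gamma$ has a
characteristic map
\[
\chi_P:H^q(\Gamma,M)\longrightarrow H^q(Y,M_P),
\]
where $M_P$ is the associated vector bundle. All our torsors are locally trivial
in the Zariski topology, and $\chi_P$ is obtained by evaluating a cocycle on the
transition functions.

\begin{lemma}\label{approx}
Fix $\Gamma$, $M$ and $q$.
\begin{itemize}
\item[\rm(a)] There is a $\Gamma$-torsor $P_0$ over a smooth connected
quasi-projective variety $B$ such that $\chi_{P_0}$ is injective in degrees at
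most $q$.
\item[\rm(b)] Suppose that a class $c(P)\in H^q(Y,M_P)$ is given for every
$\Gamma$-torsor $P\to Y$, compatibly with isomorphisms and pull-backs. Then
there is $a\in H^q(\Gamma,M)$ with $c(P)=\chi_P(a)$ for all $P$.
\end{itemize}
\end{lemma}

\begin{proof}
Embed $\Gamma$ in $\GL_r$. Let $W$ be the space of $r\times r'$ matrices and
$W^\circ$ the subset of those of rank $r$. Take $r'$ so large that
$W\setminus W^\circ$ has codimension at least $q+2$. The quotient
$B=W^\circ/\Gamma$ is a homogeneous space of $\GL_{r'}$, so it is smooth and
quasi-projective. Let $P_0=W^\circ$.

We have $H^0(W^\circ,\Oc)=\Oc(W)$ and $H^i(W^\circ,\Oc)=0$ for $0<i\le q$. The
descent spectral sequence therefore gives
\[
H^i(B,M_{P_0})=\bigoplus_{d\ge0}H^i(\Gamma,M\ot S^dW^*),\qquad i\le q ,
\]
and $\chi_{P_0}$ is the inclusion of the summand $d=0$. This proves (a).

Multiplication by $2$ on $W$ is an automorphism of the pair $(B,P_0)$, and it
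acts on the $d$th summand by $2^d$. It fixes $c(P_0)$, so
$c(P_0)=\chi_{P_0}(a)$ for some $a$. For an arbitrary torsor $P$, let
$E^\circ\subset E$ be the bundles over $Y$ associated with $W^\circ\subset W$.
On $E^\circ$ the pull-backs of $P$ and $P_0$ are isomorphic, so
$c(P)-\chi_P(a)$ vanishes there. But both maps
\[
H^q(Y,M_P)\longrightarrow H^q(E,M_P)\longrightarrow H^q(E^\circ,M_P)
\]
are injective. The first is split by the zero section. For the second, the local
cohomology sheaves along $E\setminus E^\circ$ vanish in degrees at most $q$, by
flat base change from $W$.
\end{proof}

Let $f:X\to S$ be a smooth morphism of relative dimension $n$, with relative
tangent bundle $T_f$. The formal coordinate systems along the fibres form a
$G$-torsor over $X$. We denote its characteristic map by
\begin{equation}\label{chi}
\chi_f:H^q(G,M)\longrightarrow H^q\bigl(X,M(T_f)\bigr),
\end{equation}
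and by $\chi_X$ when $S$ is a point. If $s$ is a section of $f$ with ideal $I$,
the restriction of the $G_k$-torsor to $s$ depends only on the augmented
$\Oc_S$-algebra $\Oc_X/I^{k+2}$.

\section{Positive twists of jet bundles}\label{S2}

Fix a graded subalgebra $\Fk\subset\Fu$. For a line bundle $L$ on $Y$, consider
the sheaves of groups
\[
\Kc_k(L)=\exp\Bigl(\bigoplus_{j\le k}\Fk_j\ot L^j\Bigr),\qquad
\Kc(L)=\varprojlim\Kc_k(L).
\]
A \v Cech cocycle $u=(u_{ij})$ with values in $\Kc_k(L)$ defines a torsor under
$\Gm\ltimes K_k\subset G_k$, whose associated $V$-bundle is $V\ot L^{-1}$. For
$w\le k$ we obtain a map
\[
\chi_u:H^q(\Fk)_w\longrightarrow H^q(Y,L^w).
\]
To compute it, represent a class by a regular cocycle $\varphi$ on $K_k$ that is
homogeneous of weight $w$. Its image is the class of the \v Cech cocycle
$\varphi(u_{i_0i_1},\dots,u_{i_{q-1}i_q})$.

Let $\sigma$ be a section of another line bundle $A$. Multiplication by
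$\sigma^j$ in degree $j$ is a homomorphism of Lie algebras. It thus defines a
homomorphism $\delta_\sigma:\Kc_k(L)\to\Kc_k(L\ot A)$, even where $\sigma$
vanishes. By the homogeneity of $\varphi$,
\begin{equation}\label{scale}
\chi_{\delta_\sigma u}=\sigma^w\,\chi_u .
\end{equation}

\begin{proposition}\label{positive}
For every $w\ge1$ there are a smooth connected projective variety $Y$, an ample
line bundle $L$ on $Y$, and a cocycle $u$ with values in $\Kc(L)$, such that
$\chi_u:H^*(\Fk)_w\to H^*(Y,L^w)$ is injective.
\end{proposition}

\begin{proof}
{\em Step 1: a projective base.} By Lemma~\ref{approx}(a), there is a
$K_w$-torsor over a smooth quasi-projective variety $B$ whose characteristic map
is injective on $H^*(\Fk)_w$. Choose a smooth projective $T\supset B$ such that
$T\setminus B$ is the support of an effective divisor $D$, and a finite affine
cover $\{T_i\}$ of $T$.

The sets $T_i\cap B$ are affine and $K_w$ is unipotent, so the torsor is trivial
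on each of them. Its transition functions have poles of bounded order along $D$.
Apply $\delta_\tau$, where $\tau$ is the canonical section of $L_0=\Oc(mD)$. For
large $m$ the result is a regular cocycle $u_0$ on $T$ with values in
$\Kc_w(L_0)$. Restricting to $B$, we see that $\chi_{u_0}$ is injective on
$H^*(\Fk)_w$.
\smallskip

{\em Step 2: a cyclic cover.} Choose a very ample line bundle $A$ on $T$ such
that the rational divisor classes
\begin{equation}\label{ample}
L_0+\frac{1}{2w+2}\,A\qquad\mbox{and}\qquad\frac12\,A-K_T
\end{equation}
are ample, where $K_T$ is the canonical class. Let $\pi:Y\to T$ be the cyclic
cover of degree $w+1$ branched along a smooth member of $|A^{w+1}|$. The variety
$Y$ is smooth and connected, $\pi^*A$ has a tautological section $\sigma$, and
\[
\pi_*\Oc_Y=\bigoplus_{i=0}^{w}A^{-i}\sigma^i .
\]
The line bundle $L=\pi^*(L_0\ot A)$ is ample, and
\begin{equation}\label{decomp}
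H^q(Y,L^j)=\bigoplus_{i=0}^{w}H^q\bigl(T,L_0^j\ot A^{j-i}\bigr)\,\sigma^i .
\end{equation}
Put $u=\delta_\sigma\pi^*u_0$. By \eqref{scale}, $\chi_u$ is $\chi_{u_0}$
followed by the inclusion of the summand $i=j=w$ in \eqref{decomp}. Hence it is
injective.
\smallskip

{\em Step 3: lifting to all orders.} Let $j>w$ and $0\le i\le w$. Then
\[
j-i\ \ge\ \frac{j}{w+1}\ \ge\ \frac{j}{2w+2}+\frac12 .
\]
By \eqref{ample}, the class $jL_0+(j-i)A-K_T$ is ample. Kodaira vanishing and
\eqref{decomp} now give $H^2(Y,L^j)=0$ for all $j>w$.

The sheaf $\Kc_j(L)$ is a central extension of $\Kc_{j-1}(L)$ by $\Fk_j\ot L^j$.
The obstruction to lifting a cocycle on the affine cover $\{\pi^{-1}T_i\}$ thus
lies in $\Fk_j\ot H^2(Y,L^j)$. So $u$ lifts successively to every $\Kc_j(L)$.
This does not change $\chi_u$ in weight $w$.
\end{proof}

\section{Algebraization and linear independence}\label{S3}

By a {\em bundle of formal $n$-discs} over $Y$ we mean a formal scheme
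$\FF\to Y$ with a section, locally isomorphic to the completion of
$Y\times\Ab^n$ along $Y\times0$. We denote the ideal of the section by $I$ and
put $N^*=I/I^2$, so that $I^j/I^{j+1}=S^jN^*$.

We use two standard theorems. Put $\Lambda=\Cb[[t_1,\dots,t_m]]$.
\begin{itemize}
\item {\em Grothendieck's existence theorem}~\cite[III, 5.4.1 and 5.4.5]{EGA}. A
proper formal scheme over $\Lambda$, carrying a line bundle that is ample on the
closed fibre, is the completion of a projective $\Lambda$-scheme. Morphisms
between such completions are algebraic.
\item {\em Artin's approximation theorem}~\cite[Theorem 1.10]{Ar1}. Let
$R\subset\Lambda$ be a finitely generated $\Cb[t]$-subalgebra and let $r\ge1$.
There are an affine \'etale neighbourhood $(Z,z)$ of $0\in\Ab^m$ and a
$\Cb[t]$-homomorphism $R\to\Oc(Z)$ that agrees at $z$ with the inclusion modulo
$(t)^r$.
\end{itemize}

\begin{proposition}\label{algebraize}
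Let $\FF$ be a bundle of formal $n$-discs over a smooth connected projective
variety $Y$, with $N^*$ ample, and let $\ell\ge1$. There is a smooth morphism
$F\to Y$ with a section, with $F$ quasi-projective, such that $F$ and $\FF$ are
isomorphic over $Y$ modulo $I^{\ell+1}$.

If $\alpha$ is a relative $1$-form on $\FF$ with values in a line bundle $L'$
on $Y$, then $F$ can be chosen to carry a relative $1$-form with values in $L'$
that agrees with $\alpha$ modulo $I^\ell$.
\end{proposition}

\begin{proof}
After increasing $\ell$, we may assume that
\begin{equation}\label{van}
H^1(Y,S^iN^*\ot N^*\ot L')=0\qquad\mbox{for all } i\ge\ell .
\end{equation}
Choose $j\ge1$ such that $S^jN^*$ is globally generated and $H^1(Y,S^iN^*)=0$
for all $i\ge j$. Generators of $S^jN^*$ then lift to functions $t_1,\dots,t_m$
on $\FF$, and these generate $I^j$ by Nakayama's lemma. They make $\FF$ a proper
formal scheme over $\Lambda$. An ample line bundle on $Y$ pulls back to a line
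bundle on $\FF$ that is ample on the closed fibre. Hence $\FF$ is the completion
of a closed subscheme $\widehat F\subset\Pb^e_\Lambda$, and the projection comes
from a morphism $\widehat F\to Y$.

Put $d=\dim Y+n$. At a closed point $y\in Y$, the scheme $\widehat F$ is regular
of dimension $d$, while $\Pb^e_\Lambda$ is regular of dimension $e+m$. So $Y$ is
covered by finitely many affine open subsets of $\Pb^e_\Lambda$, in each of
which $\widehat F$ is defined by $e+m-d$ equations. The scheme $\widehat F$, its
morphism to $Y$ and these local presentations are all defined over a finitely
generated $\Cb[t]$-subalgebra $R\subset\Lambda$ \cite[IV, \S8]{EGA}.

Apply Artin's theorem with $r=\ell+1$ and change the base along $R\to\Oc(Z)$. We
obtain a closed subscheme $F'\subset\Pb^e_Z$ with a morphism to $Y$. Its part
over $\Oc_{Z,z}/(t)^r$ is isomorphic over $Y$ to the part of $\FF$ over
$\Lambda/(t)^r$. In particular $Y$ is the reduced fibre of $F'$ over $z$.

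Since $r\ge2$, the tangent space of $F'$ at $y$ has dimension $d$. On the other
hand, $F'$ is defined near $y$ by $e+m-d$ equations, so its dimension at $y$ is
at least $d$. Thus $F'$ is smooth of dimension $d$ along $Y$. The morphism
$F'\to Y$ is a retraction, so it too is smooth along $Y$. The ideal $J$ of $Y$
in $F'$ contains the $t_i$, and therefore
\[
\Oc_{F'}/J^{\ell+1}\cong\Oc_\FF/I^{\ell+1}.
\]

This isomorphism carries $\alpha$ to a section of $\Omega_{F'/Y}\ot L'$ modulo
$J^\ell$. By \eqref{van}, that section lifts to the completion of $F'$ along
$Y$. The theorem on formal functions for the projective morphism $F'\to Z$
\cite[III, 4.1.5]{EGA} shows that the lift is congruent modulo $J^\ell$ to a
section defined on a neighbourhood of $Y$. We take for $F$ a sufficiently small
open neighbourhood of $Y$ in $F'$.
\end{proof}

\begin{theorem}\label{indep}
Let $n,q\ge1$, and let $M$ be a tensor module with $H^q(G,M)\ne0$. There are
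smooth projective varieties $X$ and $Y$ of dimensions $n+q$ and $q$, a morphism
$f:X\to Y$, and a section $s$ along which $f$ is smooth, such that
\[
s^*\chi_f:H^q(G,M)\longrightarrow H^q\bigl(Y,M(s^*T_f)\bigr)
\]
is injective.
\end{theorem}

\begin{proof}
The weight $w$ of $M$ is at least $q$. Apply Proposition~\ref{positive} to
$\Fk=\Fu$. Then $H^q(Y,L^w)\ne0$, so $\dim Y\ge q$. If $\dim Y>q$, then
$H^q(Y,L^{w-d})=0$ for large $d$, so restriction to a smooth member of $|L^d|$
is injective on $H^q(Y,L^w)$. Repeating this, we may assume that $\dim Y=q$.

The cocycle $u$ glues a bundle of formal $n$-discs with $N^*=V^*\ot L$, which is
ample. The bundle associated with $M$ is $M\ot L^w$. Under \eqref{HG}, the
characteristic map of this bundle of discs is the restriction of
$\chi_u\ot\mathrm{id}_M$ to the invariants, so it is injective.

Proposition~\ref{algebraize}, with $\ell=w+1$, gives a smooth morphism $F\to Y$
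having the same $G_w$-torsor along its section. Take a projective closure of $F$
over $Y$, and resolve its singularities without changing $F$.
\end{proof}

The dimension of $Y$ clearly cannot be lowered. In a stable range we also obtain
a statement about the tangent bundle of $X$ itself.

\begin{corollary}\label{absolute}
Let $M=V^{\ot a}\ot V^{*\ot b}$ with $n\ge3b$. For every $q$ there is a smooth
projective variety $X$ of dimension $n$ such that
\[
\chi_X:H^q(G,M)\longrightarrow H^q\bigl(X,T_X^{\ot a}\ot\Omega_X^{\ot b}\bigr)
\]
is injective.
\end{corollary}

\begin{proof}
We may assume that $1\le q\le b-a$ and $H^q(G,M)\neq0$. Write
$V=\Cb^q\oplus V'$, and let $G'$ and $M'$ be the objects attached to $V'$. An
invariant $i$-cochain with values in $M$ is a combination of complete
contractions of $i+b\le2b$ pairs of indices. Since $\dim V'\ge2b$, the
fundamental theorems of invariant theory show that restriction to $V'$ is an
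isomorphism of invariant complexes. Hence $H^q(G,M)\cong H^q(G',M')$.

Apply Theorem~\ref{indep} to $G'$ and $M'$. Along $s(Y)$, choose coordinates
$(x,v)$ on $X$ with $x$ pulled back from $Y$ and $v=0$ on $s(Y)$. They reduce
the structure group to the group of jets of the form
\[
(x,v)\longmapsto\bigl(\phi(x),g_x(v)\bigr),\qquad g_x(0)=0 .
\]
The projection $M\to M'$ is equivariant for this group. The scaling of $x$
grades its unipotent radical in non-negative degrees, and the part of degree
zero is the unipotent radical of $G'$. By Lemma~\ref{vanest}(b), the
$M'$-component of $s^*\chi_X$ is $s^*\chi_f$ composed with the above
isomorphism. So it is injective.
\end{proof}

\section{Classification of the natural classes}\label{S4}

\begin{definition}
A {\em natural class} of type $(q,M)$ assigns a class $c(f)\in H^q(X,M(T_f))$ to
every smooth morphism of schemes $f:X\to S$ of relative dimension $n$,
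compatibly with base change $S'\to S$ and with \'etale $S$-morphisms $X'\to X$.
\end{definition}

No cocycle formula is assumed here, nor any dependence on finitely many
derivatives.

\begin{theorem}\label{classif}
For all $n$, $q$ and every tensor module $M$, the characteristic map
\eqref{chi} is an isomorphism from $\bigl(H^q(L_1(n))\ot M\bigr)^{\GL_n}$ onto
the space of natural classes of type $(q,M)$.
\end{theorem}

\begin{proof}
Injectivity is clear for $q=0$, and follows from Theorem~\ref{indep} for
$q\ge1$.

Let $c$ be a natural class, and let $w$ be the weight of $M$. For a smooth
morphism $f:X\to Y$ with a section $s$, put $c(f,s)=s^*c(f)$. These classes
determine $c$, since for any $f:X\to S$ the class $c(f)$ is the value on the
projection $X\times_SX\to X$ with its diagonal section.
\smallskip

{\em Step 1: homogeneity.} Let $D\to Y\times\Ab^1$ be the deformation of $X$ to
the normal cone of $s$, with parameter $t$. Near a point of $s(Y)$, choose an
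\'etale map $x$ to $\Ab^n_Y$ with $x^{-1}(0)=s(Y)$. There $D$ is the pull-back
of $X$ along $(y,t)\mapsto x=ty$. So $D$ is smooth over $Y\times\Ab^1$, with
fibre coordinates $y=x/t$, and along the section $y=0$ its relative tangent
bundle is the pull-back of $s^*T_f$.

The value of $c$ on this section lies in $H^q(Y,M(s^*T_f))[t]$. Over $t\ne0$ we
have $D\cong X\times\Gm$, by a map whose derivative along the section is
multiplication by $t$. The value is therefore
\begin{equation}\label{homog}
t^w\,c(f,s).
\end{equation}
If $w<0$, this forces $c(f,s)=0$. We assume from now on that $w\ge0$.
\smallskip

{\em Step 2: reduction to torsors.} Put $\Sigma=\Spec\Cb[t]/(t^{w+1})$. For a
jet $g=g_0+\dots+g_w$ in $G_w$, with $g_j$ homogeneous of degree $j+1$, the
formula
\begin{equation}\label{nil}
t^{-1}g(ty)=g_0(y)+t\,g_1(y)+\dots+t^wg_w(y)
\end{equation}
defines an action of $G_w$ on $\Ab^n_\Sigma$. Every $G_w$-torsor $P\to Y$ thus
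has an associated smooth morphism $F(P)\to Y\times\Sigma$ with a zero section.
The value of $c$ on that section lies in $H^q(Y,M_P)\ot\Cb[t]/(t^{w+1})$. Let
$\bar c(P)$ be its coefficient of $t^w$. This is compatible with isomorphisms
and pull-backs. By Lemma~\ref{approx}(b), there is $a\in H^q(G,M)$ such that
$\bar c(P)=\chi_P(a)$ for all $P$.

Now let $P$ be the $G_w$-torsor of $f$ along $s$. The local coordinates $y$ on
$D$ define an \'etale map to affine space which is an isomorphism modulo $t$,
and hence modulo $t^{w+1}$. A change of coordinates $x'=g(x)$ changes $y$ by
\eqref{nil}. So the restriction of $D$ to $Y\times\Sigma$ is $F(P)$. Comparing
with \eqref{homog}, we find
\[
c(f,s)=\bar c(P)=s^*\chi_f(a).
\]
\end{proof}

Known computations of Lie algebra cohomology now become statements about
natural classes.

\begin{corollary}
\begin{itemize}
\item[\rm(a)] The natural classes in relative Hodge cohomology
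$H^q(X,\Omega^p_{X/S})$ are the polynomials in the Chern classes of $T_f$.
\item[\rm(b)] For given $n$ and $q$, only finitely many irreducible tensor
modules carry a nonzero natural class of degree $q$.
\end{itemize}
\end{corollary}

\begin{proof}
By \cite[Chapter 2, \S2]{Fu}, the space $(H^q(L_1(n))\ot\wedge^pV^*)^{\GL_n}$
vanishes unless $p=q\le n$, and then its dimension is the number of partitions
of $p$. The Chern monomials of degree $p\le n$ are natural, and products of
projective spaces show that they are independent. This gives (a). Part (b)
follows from the finite dimensionality of $H^q(L_1(n))$, proved in~\cite{FKK}.
\end{proof}

\section{Rozansky--Witten classes of arbitrary valence}\label{S5}

Let $V$ now carry a symplectic form $\omega$. The Hamiltonians of order at least
three form a graded subalgebra
\[
\Fh(V)=\prod_{j\ge1}S^{j+2}V^*\ \subset\ \Fu ,
\]
whose group we denote by $H(V)$.

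Let $\Gc$ be Kontsevich's complex of oriented graphs, not necessarily connected,
with all vertices of valence at least three. The degree of a graph is its number
of vertices. Its weight is the sum of the valences minus twice the number of
vertices. Placing Hamiltonians at the vertices and contracting along the edges
with $\omega^{-1}$ defines a map of complexes
\[
\Phi_V:\Gc\longrightarrow C^*\bigl(\Fh(V)\bigr)^{\Sp(V)} .
\]
It is compatible with restriction to symplectic subspaces, and in each weight it
is an isomorphism once $\dim V$ is large~\cite{Ko1}.

On a symplectic variety $X$ of dimension $\dim V$, the formal Darboux frames
form a torsor under $\Sp(V)\ltimes H(V)$ (see~\cite{BK}). Its characteristic
map, composed with $\Phi_V$, is the Rozansky--Witten map of~\cite{Ka,Ko2}:
\[
\RW_X:H^q(\Gc)\longrightarrow H^q(X,\Oc_X).
\]

\begin{theorem}\label{graphs}
For every $w\ge1$ there is a smooth quasi-projective variety $X$ with an exact
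algebraic symplectic form such that $\RW_X$ is injective on the part of weight
$w$ of $H^*(\Gc)$, in all degrees.
\end{theorem}

\begin{proof}
Choose $V$ so large that $\Phi_V$ is an isomorphism in weight $w$. Since
$\Sp(V)$ is reductive, $\Phi_V$ embeds $H^*(\Gc)_w$ in $H^*(\Fh(V))_w$. Apply
Proposition~\ref{positive} to $\Fk=\Fh(V)$, obtaining $Y$, $L$ and a cocycle
$h$.
\smallskip

{\em Step 1: a contact fibration.} On $V\times\Ab^1$ consider the contact form
\[
\alpha=dz+\tfrac12\,\omega(v,dv),
\]
and give $v$ degree $1$ and $z$ degree $2$. The vector field of a Hamiltonian in
$S^{j+2}V^*$ has a unique lift that preserves $\alpha$ and vanishes at the
origin. The lift is obtained by adding a multiple of the Hamiltonian times
$\partial_z$, so it is homogeneous of degree $j$ and vanishes to second order.
By uniqueness, lifting preserves brackets.

The cocycle $h$ therefore glues a bundle of formal discs $\FF\to Y$ with ample
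conormal bundle $(V^*\ot L)\oplus L^2$. It carries a relative $1$-form $\alpha$
with values in $L^{-2}$. By Proposition~\ref{algebraize}, we can approximate
$(\FF,\alpha)$ to any order by an algebraic pair $(F,\alpha)$, where $f:F\to Y$
is smooth with a section $s$.
\smallskip

{\em Step 2: the symplectic variety.} Let $B$ be the complement of the zero
section in $L$. Define
\[
X'=\bigl\{(m,b,\xi)\ :\ (m,b)\in F\times_YB,\ \ \xi\in T^*_mF,\ \
\xi|_{T_f}=b^2\alpha_m\bigr\}.
\]
This is an affine bundle over $F\times_YB$, so it is smooth and
quasi-projective. Let $\lambda$ be the pull-back to $X'$ of the canonical
$1$-form of $T^*F$. There is a section $\iota:B\to X'$, obtained by taking $m$
on $s(Y)$ and $\xi$ vanishing on the tangent space of $s(Y)$.

Any finite jet of $(X',d\lambda)$ along $\iota(B)$ depends only on a finite jet
of $(F,\alpha)$ along $s(Y)$. The Darboux frames of a given order depend only on
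a finite jet of the symplectic form. If the approximation is close enough, we
may therefore calculate with $\FF$ in place of $F$.

Trivialize $L$ and $\FF$ over an open subset of $Y$ with \'etale coordinates
$y$. Then
\[
\lambda=\eta\cdot dy+b^2\bigl(dz+\tfrac12\,\omega(v,dv)\bigr).
\]
Put $x=(y,b)$, $p=(\eta,-2bz)$ and $\nu=bv$. Since $\omega(v,v)=0$, we get
\[
\lambda=p\cdot dx+\tfrac12\,\omega(\nu,d\nu)+d(b^2z).
\]
Thus $(x,p,\nu)$ are Darboux coordinates for $d\lambda$, in which $\iota(B)$ is
given by $p=0$, $\nu=0$. Let $X\subset X'$ be the open set on which $d\lambda$
is non-degenerate. It contains $\iota(B)$.
\smallskip

{\em Step 3: the transition functions.} Two of these coordinate systems are
related by $x'=\phi(x)$ and $\nu'=h_x(\nu)$. Here $h_x\in H(V)$ is the pull-back
of the cocycle $h$ to $B$, where $L$ is canonically trivial. The full
transformation is
\begin{equation}\label{trans}
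(x,p,\nu)\longmapsto
\bigl(\phi(x),\ {}^t(D\phi)^{-1}(p+\mu(x,\nu)),\ h_x(\nu)\bigr),
\end{equation}
where the components of $\mu$ are, up to sign, the Hamiltonians of
$h_x^{-1}\partial h_x/\partial x_i$. Indeed, \eqref{trans} is symplectic and
preserves $\iota(B)$. Any other symplectic map with the same $x'$ and $\nu'$
differs from it by a translation of $p$ depending only on $x$, and preserving
$\iota(B)$ forces this translation to vanish.

Along $\iota(B)$, the Darboux torsor of $X$ thus reduces to the group of jets of
the form \eqref{trans}. This group is $\GL_d\ltimes Q^+$, with $d=\dim B$. The
Lie algebra of $Q^+$ consists of the Hamiltonians
\[
p\cdot\zeta(x)+\psi(x,\nu),\qquad \zeta=O(x^2),\quad\psi=O(\nu^3).
\]
The centre of $\GL_d$ gives $x$ degree $1$ and $p$ degree $-1$. It grades this
Lie algebra in non-negative degrees, and the part of degree zero is $\Fh(V)$.
The retraction of Lemma~\ref{vanest}(b) sends \eqref{trans} to the pair formed
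by $D\phi$ and $h_x$ at the centre of the frame.

For $\gamma\in H^q(\Gc)_w$, the restriction of the graph cochain to $\Fh(V)$ is
$\Phi_V(\gamma)$. By Lemma~\ref{vanest}, $\iota^*\RW_X(\gamma)$ is therefore the
characteristic class of the cocycle $h_x$ attached to $\Phi_V(\gamma)$. This is
the image of $\chi_h\Phi_V(\gamma)$ under the inclusion
\[
H^q(Y,L^w)\ \subset\ \bigoplus_{j\in\mathbb Z}H^q(Y,L^j)=H^q(B,\Oc_B).
\]
By the choice of $h$, it is nonzero whenever $\gamma\ne0$.
\end{proof}

\section{Explicit cocycles for $n=1$}\label{S6}

For $n=1$ the irreducible tensor bundles are the powers of $\Omega=\Omega_{X/S}$.
Goncharova's theorem~\cite{Go} states that for $q\ge1$ the space $H^q(L_1(1))$
has dimension two, with one class in each of the weights $(3q^2\pm q)/2$.
Theorems~\ref{indep} and~\ref{classif} give the following.

\begin{corollary}
Let $q\ge1$. Smooth families of curves have a nonzero natural class in
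$H^q(X,\Omega^{\ot w})$ if and only if $w=(3q^2\pm q)/2$. The class is then
unique up to a scalar, and it is nonzero on a section of a smooth family of
curves, not necessarily proper, over a smooth projective variety of dimension
$q$.
\end{corollary}

We write down the first three classes. For
$u(x)=x+a_1x^2+a_2x^3+a_3x^4+\cdots$, put
\[
\alpha(u)=a_1,\qquad\beta(u)=a_2-a_1^2,\qquad\gamma(u)=a_3-2a_1a_2+a_1^3 .
\]
If $v$ has coefficients $b_i$, then the first coefficients of $u\circ v$ are
\[
a_1+b_1,\qquad a_2+b_2+2a_1b_1,\qquad a_3+b_3+a_1(2b_2+b_1^2)+3a_2b_1 .
\]
It follows that $\alpha$ and $\beta$ are homomorphisms, and that
\begin{equation}\label{gamma}
\gamma(u\circ v)=\gamma(u)+\gamma(v)+\beta(u)\,\alpha(v).
\end{equation}

The classes of $\alpha$ and $\beta$ have weights $1$ and $2$. Up to constants,
they are represented by the logarithmic derivative and the Schwarzian derivative
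of the transition functions. They are the relative Chern class and the
obstruction to a relative projective structure.

\begin{proposition}
The natural class in $H^2(X,\Omega^{\ot5})$ is represented by the cocycle
\[
\varphi(u,v)=\beta(u)\,\gamma(v)+\tfrac12\,\beta(u)^2\,\alpha(v).
\]
\end{proposition}

\begin{proof}
By \eqref{gamma}, the coboundary of the first term takes the value
$\beta(u_1)\beta(u_2)\alpha(u_3)$ on $(u_1,u_2,u_3)$. The coboundary of the
second term is its negative. So $\varphi$ is a cocycle, and it has weight $5$.

Let $e_j=x^{j+1}\partial_x$. The corresponding Lie algebra cocycle is a nonzero
multiple of $e_2^*\wedge e_3^*$. The only coboundaries of weight $5$ are the
multiples of $3\,e_1^*\wedge e_4^*+e_2^*\wedge e_3^*$. Hence the class of
$\varphi$ is nonzero.
\end{proof}

Products of the two classes of degree one have weight at most $4$ in degree two.
So this class is not a polynomial in the Chern class and the Schwarzian class.

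\begin{thebibliography}{99}

\bibitem{ABM} B. Antieau, B. Bhatt and A. Mathew, Counterexamples to
Hochschild--Kostant--Rosenberg in characteristic $p$, {\em Forum Math. Sigma}
{\bf 9} (2021).

\bibitem{Ar1} M. Artin, Algebraic approximation of structures over complete
local rings, {\em Publ. Math. IH\'ES} {\bf 36} (1969), 23--58.

\bibitem{Ar2} M. Artin, Algebraization of formal moduli II. Existence of
modifications, {\em Ann. of Math.} {\bf 91} (1970), 88--135.

\bibitem{At} M. F. Atiyah, Complex analytic connections in fibre bundles,
{\em Trans. Amer. Math. Soc.} {\bf 85} (1957), 181--207.

\bibitem{ABP} M. F. Atiyah, R. Bott and V. K. Patodi, On the heat equation and
the index theorem, {\em Invent. Math.} {\bf 19} (1973), 279--330.

\bibitem{BK} R. Bezrukavnikov and D. Kaledin, Fedosov quantization in algebraic
context, {\em Mosc. Math. J.} {\bf 4} (2004), 559--592.

\bibitem{BH} R. Bott and A. Haefliger, On characteristic classes of
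$\Gamma$-foliations, {\em Bull. Amer. Math. Soc.} {\bf 78} (1972), 1039--1044.

\bibitem{FKK} B. Feigin, A. Kanel-Belov and A. Khoroshkin, On finite dimension
of homology of subalgebras of vector fields, preprint, 2022.

\bibitem{Fu} D. B. Fuks, {\em Cohomology of Infinite-Dimensional Lie Algebras},
Consultants Bureau, New York, 1986.

\bibitem{GK} I. M. Gelfand and D. A. Kazhdan, Some problems of differential
geometry and the calculation of cohomologies of Lie algebras of vector fields,
{\em Soviet Math. Dokl.} {\bf 12} (1971), 1367--1370.

\bibitem{Go} L. V. Goncharova, The cohomologies of Lie algebras of formal vector
fields on the line, {\em Funct. Anal. Appl.} {\bf 7} (1973), 91--97, 194--203.

\bibitem{Gr} H. Grauert, \"Uber Modifikationen und exzeptionelle analytische
Mengen, {\em Math. Ann.} {\bf 146} (1962), 331--368.

\bibitem{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique
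III$_1$, IV$_3$, {\em Publ. Math. IH\'ES} {\bf 11} (1961), {\bf 28} (1966).

\bibitem{HS} N. Hitchin and J. Sawon, Curvature and characteristic numbers of
hyper-K\"ahler manifolds, {\em Duke Math. J.} {\bf 106} (2001), 599--615.

\bibitem{Ho} G. Hochschild, Cohomology of algebraic linear groups,
{\em Illinois J. Math.} {\bf 5} (1961), 492--519.

\bibitem{Ka} M. Kapranov, Rozansky--Witten invariants via Atiyah classes,
{\em Compositio Math.} {\bf 115} (1999), 71--113.

\bibitem{KWZ} A. Khoroshkin, T. Willwacher and M. \v Zivkovi\'c, Differentials
on graph complexes, {\em Adv. Math.} {\bf 307} (2017), 1184--1214.

\bibitem{Ko1} M. Kontsevich, Formal (non)commutative symplectic geometry, in
{\em The Gelfand Mathematical Seminars, 1990--1992}, Birkh\"auser, 1993,
173--187.

\bibitem{Ko2} M. Kontsevich, Rozansky--Witten invariants via formal geometry,
{\em Compositio Math.} {\bf 115} (1999), 115--127.

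\bibitem{MR} H. Moscovici and B. Rangipour, Hopf algebras and universal Chern
classes, arXiv preprint, 2015.

\bibitem{Ra} A. C. Ramadoss, On the nonexistence of certain morphisms from
Grassmannian to Grassmannian in characteristic $0$, arXiv:math/0501130.

\bibitem{RW} L. Rozansky and E. Witten, Hyper-K\"ahler geometry and invariants
of three-manifolds, {\em Selecta Math.} {\bf 3} (1997), 401--458.

\bibitem{St} S. Sternberg, Minimal coupling and the symplectic mechanics of a
classical particle in the presence of a Yang--Mills field, {\em Proc. Nat. Acad.
Sci. USA} {\bf 74} (1977), 5253--5254.

\bibitem{To} B. Totaro, The Chow ring of a classifying space, in {\em Algebraic
$K$-theory (Seattle, 1997)}, Proc. Sympos. Pure Math. {\bf 67}, 1999, 249--281.

\end{thebibliography}

\end{document}
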